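\documentclass[a4paper,openany]{report}
\usepackage{amsmath,amssymb,theorem}
\renewcommand\theta{\vartheta}
\renewcommand\phi{\varphi}
\newcommand\Z{\mathbf{Z}}
\newcommand\C{\mathbf{C}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Qb{\overline{\mathbf{Q}}}
\newcommand\Ha{\mathcal{H}}
\newcommand\cF{\mathcal{F}}
\newcommand\cS{\mathcal{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Sh{\operatorname{Sh}}
\newcommand\SL{\operatorname{SL}}
\newcommand\qed{\hfill $\Box$\smallskip}
\newcommand\proof[1][]{\par\noindent{\bf Proof#1:}\ \ignorespaces}
\newtheorem{proposition}{Proposition}[chapter]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
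\newtheorem{main}{Theorem}
\renewcommand\themain{\Alph{main}}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}}

\begin{document}
\title{A Converse Theorem for Mock Theta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Introduction}
\section*{Mock $\theta$-functions and their shadows}

Ramanujan's mock $\theta$-functions have two quite different features. They are given by Eulerian series, such as
\[
f(q)=\sum_{n\geq0}\frac{q^{n^2}}{(1+q)^2\cdots(1+q^n)^2},
\]
so their coefficients are integers. And near the roots of unity they behave almost like modular forms.

The second feature was explained by Zwegers \cite{Zw}. Write $q=e^{2\pi i\tau}$, with $\tau$ in the upper half plane $\Ha$, and for a cusp form $g$ of weight $3/2$ put
\[
g^*(\tau):=\int_{-\overline\tau}^{i\infty}\frac{g(z)}{\sqrt{-i(z+\tau)}}\,dz .
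\]
A mock $\theta$-function, multiplied by a suitable power of $q$, becomes modular of weight $1/2$ when one adds $g^*$, for a form $g$ now called its \emph{shadow}. More generally, Zwegers's indefinite $\theta$-series of type $(r-1,1)$ with rational data become modular when one adds a finite sum $\sum f_jg_j^*$, in which the $f_j$ are modular forms. Functions that behave in this way are called \emph{mixed mock modular forms} \cite{DMZ}.

In these constructions the shadows are always unary theta series, and Zagier \cite{Za} made this part of the definition of a mock $\theta$-function. The transformation law gives no reason for such a restriction, because every cusp form of weight $3/2$ is a shadow \cite{BF}.

Bruinier and Ono \cite{BO} proposed an arithmetic reason: other shadows should produce transcendental coefficients. They considered normalized forms of weight $1/2$ whose shadow corresponds to a newform of weight 2. They showed that the coefficient at a suitable fundamental discriminant is algebraic exactly when the central derivative of a twisted $L$-function vanishes. Cheng and Duncan \cite{CD} used their work to classify the optimal mock Jacobi forms with rational coefficients. In the other direction, Bruinier and Schwagenscheidt \cite{BS} and Li and Schwagenscheidt \cite{LS} constructed forms with unary theta shadows and rational or integral coefficients.

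These results concern pure forms. Indefinite $\theta$-series, however, are usually mixed, and so are many Eulerian series (see \cite{LO}). For mixed forms I know of no converse theorem, and there are two obstacles to proving one. First, Hecke operators no longer reduce the problem to a single eigenform. Second, the $f_j$ may involve arbitrary complex constants. Hence even linear independence over $\Qb$ of the coefficients of the pure forms would not exclude cancellation.

\section*{This paper}

This paper deals with the following question. \emph{Is there a mixed mock modular form with algebraic coefficients, and with shadows of weight $3/2$, that cannot be obtained from Zwegers's constructions?} We show that for cuspidal shadows on congruence subgroups there is none.

Say that a $q$-series has \emph{finite rank} if its coefficients span a finite-dimensional vector space over $\Qb$. A series with algebraic coefficients has finite rank, and so does every modular form. For rational $\alpha\in(0,1)$ consider the Lerch sum
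\[
\mu_\alpha(\tau):=\frac{q^{-\alpha^2/2}}{\sum_{n\in\Z}q^{n^2/2}}\ \sum_{n\in\Z}\frac{q^{n^2/2+n+\alpha}}{1-q^{n+\alpha}}
=\frac{q^{-\alpha^2/2}}{\sum_{n\in\Z}q^{n^2/2}}\Bigl(\sum_{n\geq0,\,j>0}-\sum_{n<0,\,j\leq0}\Bigr)q^{n^2/2+(n+\alpha)j}.
\]
It is an indefinite binary $\theta$-series divided by a unary one, and it has integer coefficients.

\begin{main}\label{A}
Let $F$ be a mixed mock modular form of any weight $k\in\frac12\Z$, with completion $F+\sum_j f_jg_j^*$. Here the $f_j$ are linearly independent weakly holomorphic modular forms and the $g_j$ are cusp forms of weight $3/2$, all on congruence subgroups. The following are equivalent:
\begin{description}
\item[(1)] The Fourier expansion of $F$ at $i\infty$ has finite rank.
\item[(2)] Every $g_j$ is a linear combination of unary theta series.
\item[(3)] $F(\tau)=h_0(\tau)+\sum_{i=1}^n h_i(\tau)\mu_{\alpha_i}(c_i\tau)$, with $c_i\in\Q_{>0}$ and with weakly holomorphic modular forms $h_0$ of weight $k$ and $h_1,\dots,h_n$ of weight $k-\frac12$.
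\item[(4)] $F$ is a $\C$-linear combination of mixed mock modular forms of weight $k$ with integer coefficients.
\end{description}
In particular, suppose that the coefficients of $F$ are algebraic. Then they lie in a number field and have bounded denominators, and every Galois conjugate of $F$ is again a mixed mock modular form.
\end{main}

So the two features of Ramanujan's functions together force the shadows to be unary theta series. Nothing is assumed about the level, the character, the principal parts or the action of Hecke operators.

The essential implication is $(1)\Rightarrow(2)$. We deduce it from a stronger statement, in which the $f_j$ need not be modular, or even convergent.

\begin{main}\label{B}
Let $M_1,\dots,M_n$ be mock modular forms of weight $1/2$ on congruence subgroups, with cuspidal shadows $g_1,\dots,g_n$. Let $f_1,\dots,f_n$ be formal $q$-series of finite rank that are linearly independent over $\C$. If $\sum_j f_jM_j$ has finite rank, then every $g_j$ is a linear combination of unary theta series.
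\end{main}

Chapter 1 contains the definitions and the facts we need about Lerch sums.

In Chapter 2 we consider logarithms of algebraic points on a commutative algebraic group. We show that the linear relations between their images under an arbitrary \emph{complex} linear form are compatible with the Galois action, up to a space of finite dimension. The tool is a theorem of six exponentials type. This removes the second obstacle.

In Chapter 3 we write the coefficients of every mock modular form of weight $1/2$ in terms of such logarithms. The coefficient of $q^m$ comes from a Heegner point over $\Q(\sqrt{-m})$.

In Chapter 4 we combine these results. The inertia group at a large prime $p$ cuts out of each $M_j$ a series whose exponents are divisible by $p$. Such series are too widely spaced to cancel after multiplication by the $f_j$. This removes the first obstacle, and the Gross--Zagier formula then finishes the proof. The last section lists the cases that the method does not reach.

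\chapter{Mock Modular Forms and Lerch Sums}
\section{Introduction}

In this chapter we fix our conventions and show that the functions $\mu_\alpha$ account for all unary theta shadows. The material is standard.

\section{Definitions}

We regard $\Qb$ as a subfield of $\C$. A \emph{$q$-series} is a formal sum $\sum c(m)q^m$ in which $m$ runs through $\frac1N\Z$, for some $N$, and is bounded below. The $q$-series of finite rank form a $\C$-algebra, which we denote by $\cF$. For an arithmetic progression $\Pi=\beta+R\Z$, with $\beta\in\Q$ and $R\in\Q_{>0}$, we write $f|\Pi$ for the part of $f$ with exponents in $\Pi$.

Let $k\in\frac12\Z$ and let $\eta$ be the Dedekind eta-function. A function $f$ on $\Ha$ is \emph{modular of weight $k$} if $f\eta^{-2k}$ is invariant under some principal congruence subgroup and grows at most exponentially at the cusps. If $f$ is also holomorphic on $\Ha$, it is a \emph{weakly holomorphic modular form}. Both notions are preserved by the weight $k$ action of $\operatorname{GL}_2^+(\Q)$.

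The weakly holomorphic forms of weight $k$ are spanned by forms with integer coefficients. To see this, multiply by a power of $\eta$ and use \cite[Theorem 3.52]{Sh}. In particular they lie in $\cF$.

Let $\cS$ be the space of cusp forms of weight $3/2$, of all levels. Let $\Theta\subset\cS$ be the span of the unary theta series $g_\alpha(c\tau)$, where $c\in\Q_{>0}$, $\alpha\in\Q\cap(0,1)$ and
\[
g_\alpha(\tau):=\sum_{\nu\in\alpha+\Z}\nu q^{\nu^2/2}.
\]

\begin{definition}
A holomorphic function $M$ on $\Ha$ is a \emph{mock modular form with shadow} $g\in\cS$ if $M+g^*$ is modular of weight $1/2$.

A holomorphic function $F$ on $\Ha$ is a \emph{mixed mock modular form} of weight $k$ if $F+\sum_jf_jg_j^*$ is modular of weight $k$, for finitely many $g_j\in\cS$ and weakly holomorphic forms $f_j$ of weight $k-\frac12$.
\end{definition}

We identify these functions with their Fourier expansions at $i\infty$.

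\begin{proposition}\label{basic}
Let $M$ be a mock modular form with shadow $g$. Then
\begin{description}
\item[(1)] any other mock modular form with shadow $g$ differs from $M$ by an element of $\cF$,
\item[(2)] $c^{-1/2}M(c\tau-b)$ is a mock modular form with shadow $g(c\tau+b)$, for $c\in\Q_{>0}$ and $b\in\Q$,
\item[(3)] $M|(-\Pi)$ is a mock modular form with shadow $g|\Pi$.
\end{description}
\end{proposition}
\proof (1) The difference is a weakly holomorphic modular form.\\
(2) Substitute $w=cz+b$ in the period integral.\\
(3) If $\Pi=\beta+R\Z$ and $n$ is sufficiently divisible, then
\[
g|\Pi=\frac1n\sum_{j=0}^{n-1}e^{-2\pi i\beta j/R}\,g(\tau+j/R).
\]
Now apply (2). \qed

\section{Lerch sums}

\begin{proposition}\label{lerch}
The function $2i\mu_\alpha$ is a mock modular form with shadow $g_\alpha$. Hence every $g\in\Theta$ is the shadow of a linear combination of functions $\mu_\alpha(c\tau)$, and every mock modular form with shadow in $\Theta$ has finite rank.
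\end{proposition}
\proof We use the functions $\mu$, $R$ and $\tilde\mu=\mu+\frac i2R$ of \cite[Chapter 1]{Zw}. Put $a=\alpha-\frac12$, $u=\alpha\tau$ and $v=\frac12(\tau-1)$. Then $\mu_\alpha=q^{-a^2/2}\mu(u,v;\tau)$ and $u-v=a\tau+\frac12$. By \cite[Theorem 1.16]{Zw}, with $b=-\frac12$, we have $g_\alpha^*=-q^{-a^2/2}R(a\tau+\frac12;\tau)$. So
\[
2i\mu_\alpha+g_\alpha^*=2i\,q^{-a^2/2}\,\tilde\mu(u,v;\tau).
\]
By \cite[Theorem 1.11]{Zw}, $\tilde\mu$ satisfies the transformation laws of a Jacobi form of weight $1/2$, with the multiplier of $\eta^{-3}$. The right hand side is its specialization at a torsion point, so it is modular of weight $1/2$. The other assertions follow from Proposition \ref{basic}. \qed

\chapter{Logarithms of Algebraic Points}
\section{Introduction}

This chapter contains the transcendence theory, and no modular forms. We use the following theorem of Waldschmidt \cite[Theorem 1.1]{Wdt}, in a slightly weakened form.

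\begin{theorem}[Waldschmidt]\label{wald}
Let $E$ be a connected commutative algebraic group of dimension $d$ over $\Qb$. Let $V$ be a complex hyperplane in $\Lie E(\C)$, and let $W\subset V$ be a subspace of dimension $t$ defined over $\Qb$. Suppose that $V$ does not contain the Lie algebra of any algebraic subgroup over $\Qb$ of positive dimension. Then every subgroup $Y\subset V$ with $\exp Y\subset E(\Qb)$ has rank at most $2d(d-1-t)$.
\end{theorem}

We need a version for linear combinations of logarithms with algebraic coefficients of unbounded degree. Bounds of that kind are due to Roy \cite{Roy} for the multiplicative group, and to Roy and Waldschmidt \cite{RW} in general. Part (1) of Proposition \ref{rel} is a variant of their result. We give its proof because we need a description of the exceptional relations.

\section{Linear relations}

\begin{definition}
A \emph{datum} is a pair $(E,\ell)$. Here $E$ is a commutative algebraic group over $\Q$ that is an extension of an abelian variety $A$ by a vector group $U$, and $\ell$ is any $\C$-linear form on $\Lie E(\C)$.
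\end{definition}

Fix a datum. The kernel $\Lambda$ of the exponential map of $E$ is $H_1(A(\C),\Z)$. So $\ell|_\Lambda$ is a class in $H^1(A(\C),\C)$. Its component of type $(1,0)$ is a holomorphic differential on $A$, which we call $\omega_\ell$.

Consider the $\Q$-vector spaces
\[
\cL:=\{u\in\Lie E(\C)\mid \exp u\in E(\Qb)\},\qquad \cM:=A(\Qb)\otimes\Q .
\]
The exponential map gives a surjection $\cL\to\cM$, written $u\mapsto[u]$. If we identify $U$ with its Lie algebra, the kernel is $\Q\Lambda+U(\Qb)$. Let $\cP\subset\C$ be the $\Qb$-span of the values of $\ell$ on this kernel. It has finite dimension, and we get a $\Qb$-linear map
\[
\lambda:\Qb\otimes_\Q\cM\longrightarrow\C/\cP,\qquad \alpha\otimes[u]\longmapsto\alpha\,\ell(u).
\]
We let $\Gal(\Qb/\Q)$ act on $\Qb\otimes\cM$ through the second factor only. For $P\in\cM$, let $B_P$ be the smallest abelian subvariety of $A$ over $\Qb$ with $P\in B_P(\Qb)\otimes\Q$.

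\begin{proposition}\label{rel}
There is a $\Qb$-subspace $\cR\subset\ker\lambda$ with the following properties:
\begin{description}
\item[(1)] $\dim_{\Qb}(\ker\lambda/\cR)\leq2(\dim E)^2$,
\item[(2)] $\cR$ is stable under $\Gal(\Qb/L)$ for some number field $L$,
\item[(3)] if $1\otimes P\in\cR$, then $\omega_\ell$ vanishes on $B_P$.
\end{description}
\end{proposition}
\proof If $\ell=0$, take the whole space. So let $\ell\neq0$, and put $e=\dim E$.

Let $K\subset\Qb$ be a number field of degree $n$, with ring of integers $\mathcal O_K$. The group $E_K:=\mathcal O_K\otimes_\Z E\cong E^n$ has Lie algebra $K\otimes_\Q\Lie E(\C)$. The map
\[
\phi:K\otimes_\Q\Lie E(\C)\longrightarrow\Lie E(\C),\qquad\alpha\otimes u\longmapsto\alpha u
\]
is surjective and defined over $\Qb$. The hyperplane $V_K:=\ker(\ell\circ\phi)$ is stable under the action of $K$ on the first factor.

Let $H_K$ be the largest connected algebraic subgroup of $E_K$ over $\Qb$ whose Lie algebra lies in $V_K$. By maximality it is stable under $\mathcal O_K$. Its image $B_K$ in $\mathcal O_K\otimes A$ is an abelian subvariety, and
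\[
\cR_K:=B_K(\Qb)\otimes\Q
\]
is a $K$-subspace of $K\otimes\cM$. If $K\subset K'$, then $H_K$ maps into $H_{K'}$, so $\cR_K\subset\cR_{K'}$. Hence $\cR:=\bigcup_K\cR_K$ is a $\Qb$-subspace. A point of $B_K(\Qb)$ lifts to $H_K(\Qb)$, and the lift has a logarithm in $\Lie H_K\subset V_K$. So $\cR\subset\ker\lambda$.

\smallskip\noindent
(1) Let $x_1,\dots,x_r\in\ker\lambda$, with $r>2e^2$. By the definition of $\cP$ we can lift them to elements $\tilde x_i\in\Qb\otimes\cL$ on which $\ell\circ\phi$ vanishes. Choose $K$ such that all $\tilde x_i$ lie in $K\otimes\cL$.

We apply Theorem \ref{wald} to the group $E_K/H_K$ and the hyperplane $V_K/\Lie H_K$. The hypothesis holds by the maximality of $H_K$. For $W$ we take the image of $\ker\phi$. Then $d\leq ne$ and $d-t\leq e$. So the image of $V_K\cap(K\otimes\cL)$ in $V_K/\Lie H_K$ has dimension at most $2ne^2$ over $\Q$, and therefore at most $2e^2$ over $K$. Hence a non-trivial $K$-linear combination of the $\tilde x_i$ lies in $\Lie H_K$. The same combination of the $x_i$ lies in $\cR_K$.

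\smallskip\noindent
(2) Let $L$ be a number field over which all endomorphisms of $A$ are defined. Every abelian subvariety of $A^n$ is the image of an endomorphism of $A^n$, so it is defined over $L$. This applies to all the $B_K$.

\smallskip\noindent
(3) Choose $K$ with $1\otimes P\in\cR_K$. Then $x\mapsto1\otimes x$ maps $B_P$ into $B_K$. The kernel of $H_K\to B_K$ is a vector group, so $H_1(B_K,\Z)$ is the period lattice of $H_K$, and it lies in $V_K$. For $\gamma\in H_1(B_P,\Z)$ we get $\ell(\gamma)=\ell(\phi(1\otimes\gamma))=0$. So the class $\ell|_\Lambda$ restricts to zero on $B_P$. Restriction respects the Hodge decomposition, so $\omega_\ell$ restricts to zero as well. \qed

\section{Separation by a large prime}

For $c\in\Q^\times$, let $\chi_c$ be the character of $\Gal(\Qb/\Q)$ given by $\sigma(\sqrt c)=\chi_c(\sigma)\sqrt c$. We use the same symbol for the corresponding Dirichlet character. For $m\in\Q_{>0}$ put
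\[
\cM_m:=\{P\in\cM\mid \sigma P=\chi_{-m}(\sigma)P\text{ for all }\sigma\in\Gal(\Qb/\Q)\}.
\]
This space depends only on the square class of $m$. By the Mordell--Weil theorem it has finite dimension.

\begin{corollary}\label{sep}
Let $\cC\subset\C/\cP$ be a $\Qb$-subspace of finite dimension. There is a number $p_0$ with the following property. Suppose that $x=\sum_mx_m$ is a finite sum with $x_m\in\Qb\otimes\cM_m$, and that $\lambda(x)\in\cC$. Then for every prime $p>p_0$
\[
\sum_{\operatorname{ord}_p(m)\text{ odd}}x_m\ \in\ \cR .
\]
\end{corollary}
\proof By (1) of Proposition \ref{rel}, the space $\lambda^{-1}(\cC)$ is spanned by $\cR$ and finitely many other elements. Enlarge the field $L$ in (2) so that it is Galois over $\Q$ and these elements lie in $\Qb\otimes A(L)$. Then $1-\sigma$ maps $\lambda^{-1}(\cC)$ into $\cR$, for every $\sigma\in\Gal(\Qb/L)$.

Let $p$ be an odd prime that is unramified in $L$. Choose $\sigma$ in an inertia group at $p$ with $\sigma(\sqrt p)=-\sqrt p$. Then $\sigma$ fixes $L$, and $\chi_{-m}(\sigma)=(-1)^{\operatorname{ord}_p(m)}$. So the sum in the statement equals $\frac12(1-\sigma)x$. \qed

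\chapter{Fourier Coefficients and Heegner Points}
\section{Introduction}

In this chapter we show that, up to finite rank, every mock modular form is a series of the following kind.

\begin{definition}
A \emph{logarithmic series} for the datum $(E,\ell)$ is a $q$-series
\[
\sum_{m>0}m^{-1/2}\,\ell(u_m)\,q^m,\qquad\text{with } u_m\in\cL\text{ and }[u_m]\in\cM_m .
\]
\end{definition}

Finitely many data $(E_i,\ell_i)$ have a product $(\prod E_i,\sum\ell_i)$. A logarithmic series for one of the factors is also one for the product, and the logarithmic series for a given datum are closed under addition.

The connection between mock modular forms and Heegner points is due to Bruinier and Ono \cite{BO}; see also \cite{Br}. We use the theta lift of \cite{AGOR} and \cite{AS}, because it gives all the coefficients. Waldspurger's theory then takes us to arbitrary shadows.

\section{A building block}

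By a \emph{newform} we mean a normalized cuspidal newform of weight 2 on some $\Gamma_0(N)$. Its coefficients are real. Let $G=\sum a_G(n)q^n$ be a newform of level $N$, and put $\omega_G=2\pi iG(z)\,dz$.

For $r\in\Z/2N\Z$ and $D\equiv r^2\bmod 4N$, let $\cQ_{D,r}$ be the set of integral binary quadratic forms $[Na,b,c]$ of discriminant $D$ with $b\equiv r\bmod 2N$.

If $D>0$, each $Q\in\cQ_{D,r}$ defines an oriented geodesic $C_Q$ on $X_0(N)$. The components of the \emph{Shintani lift} of $G$ are
\[
g_{G,r}(\tau):=\sum_{D>0}\Bigl(\sum_{Q\in\cQ_{D,r}/\Gamma_0(N)}\int_{C_Q}G(z)\,dz\Bigr)q^{D/4N}.
\]
They lie in $\cS$, and their span is stable under $\SL_2(\Z)$. The reflection $\iota(z)=-\overline z$ takes $C_{[Na,b,c]}$ to $C_{[-Na,b,-c]}$, which shows that the coefficients are purely imaginary. The set $\cQ_{1,1}$ consists of the class of $[0,1,0]$. So
\begin{equation}\label{first}
\text{the coefficient of $q$ in $g_{G,1}(4N\tau)$ is }\pm\frac{i}{2\pi}L(G,1).
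\end{equation}

If $D<0$, let $Z(D,r)$ be the Heegner divisor on $X_0(N)$. It is the sum of the roots of the positive definite forms in $\cQ_{D,r}/\Gamma_0(N)$, each divided by the order of its stabilizer in $\Gamma_0(N)/\{\pm1\}$. It is defined over $\Q(\sqrt D)$. Both complex conjugation, which acts as $\iota$, and the Fricke involution $w_N$ take it to $Z(D,-r)$; see \cite{GKZ} or \cite{BO}. Hence
\[
y(D,r):=Z(D,r)-Z(D,-r)
\]
has degree zero, and the Galois group acts on it by $\chi_D$.

We use the following result from \cite[Sections 4 and 5]{AS}. It is the case $k=0$, for the lattice attached to $\Gamma_0(N)$. Here $\xi_k=2i(\operatorname{Im}\tau)^k\,\overline{\partial/\partial\overline\tau}$ is the operator of \cite{BF}.

\begin{theorem}[Alfes-Neumann and Schwagenscheidt]\label{millson}
Let $\Phi$ be a harmonic weak Maass form of weight $0$ on $\Gamma_0(N)$, with $\xi_0\Phi$ a non-zero multiple of $G$. Then there is a vector-valued harmonic weak Maass form of weight $1/2$ whose component $r$ has the following properties:
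\begin{description}
\item[(1)] The terms with positive exponent in its holomorphic part are, up to a non-zero constant, $\sum_{D<0}|D|^{-1/2}\,\Phi(y(D,r))\,q^{|D|/4N}$.
\item[(2)] Its image under $\xi_{1/2}$ is a non-zero multiple of $g_{G,r}$ plus an element of $\Theta$.
\end{description}
\end{theorem}

\begin{lemma}\label{block}
Let $c\in\Q_{>0}$ and $a\in\C^\times$, and let $\Pi$ be an arithmetic progression. Then $a\,g_{G,r}(4Nc\tau)|\Pi$ is the shadow of a mock modular form that is the sum of an element of $\cF$ and a logarithmic series. The datum and the series can be chosen such that
\begin{description}
\item[(1)] $A$ is the twist of the Jacobian $J_0(N)$ by $\chi_c$,
\item[(2)] $\omega_\ell$ is a non-zero multiple of $\omega_G$,
\item[(3)] $[u_m]$ is the class of $y(D,r)$ if $m=c|D|\in-\Pi$, with $D<0$ and $D\equiv r^2\bmod4N$, and $u_m=0$ for all other $m$.
\end{description}
\end{lemma}
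\proof Every class in $H^1(X_0(N),\C)$ is represented by a meromorphic differential whose only pole is the cusp $\infty$. Choose such a differential $\omega'$ in the class of $-\overline{\omega_G}$. Then $\omega'+\overline{\omega_G}=d\Phi$, where $\Phi$ is as in Theorem \ref{millson}.

Up to a non-zero constant, $\xi_{1/2}(g^*)$ is the form obtained from $g$ by conjugating its coefficients. This operation preserves $\Theta$ and changes the sign of $g_{G,r}$. So Theorem \ref{millson} and Proposition \ref{lerch} give a mock modular form with shadow $g_{G,r}$ that is congruent modulo $\cF$ to a non-zero multiple of
\begin{equation}\label{trace}
\sum_{D<0}|D|^{-1/2}\,\Phi(y(D,r))\,q^{|D|/4N}.
\end{equation}

Let $C$ be a 1-chain on $X_0(N)\setminus\{\infty\}$, with rational coefficients and boundary $y(D,r)$. Since $\iota^*\omega_G=\overline{\omega_G}$, we have
\[
\Phi(y(D,r))=\int_C\omega'+\int_{\iota C}\omega_G=\int_C(\omega'-\omega_G)+\int_{C+\iota C}\omega_G .
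\]
The chain $C+\iota C$ is closed. So the last integral lies in the $\Q$-span of the periods of $\omega_G$, and it contributes a series of finite rank to \eqref{trace}.

Let $E_0$ be the generalized Jacobian of $X_0(N)$ with modulus $n\cdot\infty$, where $n$ is the order of the pole of $\omega'$ (see \cite[Chapter V]{Se}). It is defined over $\Q$ and is an extension of $J_0(N)$ by a vector group. Its Lie algebra is dual to the space of differentials with polar divisor at most $n\cdot\infty$. So $\omega'-\omega_G$ defines a linear form $\ell_0$ on this Lie algebra. Integration over $C$ defines an element $u\in\cL$, with
\[
[u]=\text{the class of }y(D,r),\qquad\ell_0(u)=\int_C(\omega'-\omega_G).
\]
The cohomology class of $\ell_0$ is that of $-\overline{\omega_G}-\omega_G$. Hence $\omega_{\ell_0}=-\omega_G$.

Now replace $\tau$ by $4Nc\tau$ and restrict to $-\Pi$, using Proposition \ref{basic}. The exponent $|D|/4N$ becomes $m=c|D|$. Let $E$ be the twist of $E_0$ by $\chi_c$, which does not change the group over $\Qb$. On the twist, the Galois group acts on $[u]$ by $\chi_D\chi_c=\chi_{-m}$. Finally, absorb all constant factors into $\ell_0$ to get $\ell$. \qed

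\section{Arbitrary shadows}

The metaplectic cover of $\SL_2(\Q)$ acts on $\cS$, and the action extends to a smooth action of the metaplectic group over the finite adeles. Let $\cS'$ be the orthogonal complement of $\Theta$ for the Petersson product. It is stable under $\tau\mapsto c\tau$, and it is a direct sum of irreducible subspaces $\pi$. For each $\pi$, let $\pi_1$ be the quotient of $\pi$ by the span of the forms
\[
h(\tau+b)-e^{2\pi ib}h(\tau)\qquad(h\in\pi,\ b\in\Q).
\]
The following theorem collects results of Waldspurger \cite{W1,W2}; see also \cite{BM}.

\begin{theorem}[Waldspurger]\label{shimura}
To each irreducible $\pi\subset\cS'$ there is attached a newform $\Sh(\pi)$, with the following properties:
\begin{description}
\item[(1)] Suppose that some element of $\pi$ has a non-zero coefficient at $q^c$. Let $G$ be the newform belonging to $\Sh(\pi)\otimes\chi_c$, and let $N$ be its level. Then $L(G,1)\neq0$, and the forms $g_{G,r}(4Nc\tau)$ lie in $\pi$.
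\item[(2)] $\dim\pi_1\leq1$.
\item[(3)] For each newform $G$ there is at most one $\pi$ with $\Sh(\pi)=G$ and $\pi_1\neq0$.
\end{description}
\end{theorem}

\begin{remark}
The dictionary with the adelic statements is as follows. Part (1) says that a representation with a non-zero $\psi_c$-Whittaker coefficient is the $\psi_c$-theta lift of a cuspidal representation of $\operatorname{PGL}_2$ with non-zero central value. The space $\pi_1$ is the tensor product of the local $\psi$-Whittaker quotients at the finite places, so (2) is the uniqueness of Whittaker models. Part (3) holds because each local packet has exactly one $\psi$-generic member, and because of multiplicity one.
\end{remark}

\begin{lemma}\label{span}
Let $\pi$, $c$, $G$ and $N$ be as in (1) of Theorem \ref{shimura}. Then $\pi$ is spanned by the forms $g_{G,r}(4Nct^2\tau)|\Pi$, where $t\in\Q^\times$ and $\Pi$ is an arithmetic progression.
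\end{lemma}
\proof By \eqref{first}, the form $g_{G,1}(4Nc\tau)$ is non-zero, so it generates $\pi$. Every element of $\operatorname{GL}_2^+(\Q)$ is an element of $\SL_2(\Z)$ times an upper triangular matrix, and the span of the $g_{G,r}$ is stable under $\SL_2(\Z)$. So $\pi$ is spanned by the forms $g_{G,r}(4Nct^2\tau+b)$ with $t\in\Q^\times$ and $b\in\Q$. The rational translates of a $q$-series span the same space as its restrictions to arithmetic progressions. \qed

\begin{proposition}\label{log}
Every $g\in\cS$ is the shadow of a mock modular form. Every mock modular form is the sum of an element of $\cF$ and a logarithmic series. For finitely many forms we can use the same datum.
\end{proposition}
\proof By Lemma \ref{span}, $g$ is the sum of an element of $\Theta$ and finitely many forms as in Lemma \ref{block}. Apply Proposition \ref{lerch}, Lemma \ref{block} and (1) of Proposition \ref{basic}, and take the product of the data. \qed

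\section{Points of infinite order}

Let $A_G$ be the quotient of $J_0(N)$ attached to $G$. Its holomorphic differentials are spanned by the Galois conjugates of $\omega_G$.

\begin{lemma}\label{nontorsion}
Let $L(G,1)\neq0$, let $R$ be a positive multiple of $8N$, and let $p_0$ be given. Then there is a positive integer $m\equiv-1\bmod R$ such that $\operatorname{ord}_p(m)$ is odd for some prime $p>p_0$, and $y(-m,1)$ has non-zero image in $A_G(\Qb)\otimes\Q$.
\end{lemma}
\proof The sign in the functional equation of $L(G,s)$ is $+1$. By Bump, Friedberg and Hoffstein \cite{BFH}, there are infinitely many fundamental discriminants $D<0$ such that all primes dividing $R$ split in $\Q(\sqrt D)$ and $L'(G\otimes\chi_D,1)\neq0$. These $D$ are odd and squarefree, and they are squares of units modulo $R$. Choose two of them, $D_1\neq D_2$, each with a prime factor greater than $p_0$, and an integer $r$, such that $D_1\equiv D_2\equiv r^2\bmod R$.

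Let $D$ be $D_1$ or $D_2$. The involution $w_N$ acts on $A_G$ as $-1$, and differences of cusps are torsion. So in $A_G(\Qb)\otimes\Q$ we have
\[
y(D,r)=2\bigl(Z(D,r)-\deg Z(D,r)\cdot\infty\bigr).
\]
By the Gross--Zagier formula \cite{GZ}, the height of the $G$-component of this point is a non-zero multiple of $L(G,1)L'(G\otimes\chi_D,1)$. So the point is non-zero.

Let $t$ be a prime with $t\nmid D_1D_2$ and $rt\equiv1\bmod R$. Then $Dt^2\equiv1\bmod R$. The Hecke relation $T_tZ(D,r)=Z(Dt^2,rt)+\chi_D(t)Z(D,r)$ (see \cite{GKZ}) gives
\[
y(Dt^2,1)=\bigl(T_t-\chi_D(t)\bigr)\,y(D,r).
\]
On $A_G(\Qb)\otimes\Q$ this operator acts as the element $a_G(t)-\chi_D(t)$ of the coefficient field of $G$.

The character $\chi_{D_1}\chi_{D_2}$ is non-trivial, and its conductor is prime to $R$. By Dirichlet's theorem we can therefore choose $t$ with $\chi_{D_1}(t)\neq\chi_{D_2}(t)$. Then $a_G(t)\neq\chi_D(t)$ for at least one of the two values of $D$, and we take $m=|D|t^2$. \qed

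\chapter{The Converse Theorem}
\section{Introduction}

We first treat a single mock modular form, and then reduce the general case to it. For a shadow that corresponds to a newform, the first step is close to the work of Bruinier and Ono \cite{BO}. Here the shadow is arbitrary and we know the expansion at only one cusp. We therefore separate the eigenforms on the abelian variety.

\section{Pure forms}

\begin{proposition}\label{pure}
If a mock modular form $M$ has finite rank, then its shadow $g$ lies in $\Theta$.
\end{proposition}
\proof Suppose not. By Proposition \ref{lerch} we may assume that $0\neq g\in\cS'$. After rescaling $\tau$ we may also assume that the coefficient of $q^1$ in $g$ is non-zero. Write $g$ as a finite sum $\sum g_\pi$ with $g_\pi\in\pi$, and choose $\pi^0$ such that the coefficient of $q^1$ in $g_{\pi^0}$ is non-zero. Let $G=\Sh(\pi^0)$, of level $N$. By (1) of Theorem \ref{shimura}, $L(G,1)\neq0$ and $g_{G,1}(4N\tau)\in\pi^0$.

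\smallskip\noindent{\it Step $1$: restriction to a progression.}
The coefficient of $q^1$ is a non-zero linear form on $\pi^0_1$, and this space has dimension 1. So by \eqref{first} there is an $a\neq0$ such that $g_{\pi^0}-a\,g_{G,1}(4N\tau)$ maps to zero in $\pi^0_1$. If $\pi\neq\pi^0$ and $\Sh(\pi)=G$, then $\pi_1=0$ by (3) of Theorem \ref{shimura}.

Let $\Pi=1+R\Z$. Restriction to $\Pi$ kills $h(\tau+b)-e^{2\pi ib}h(\tau)$ as soon as $Rb\in\Z$. So for a sufficiently divisible multiple $R$ of $8N$ we have
\begin{equation}\label{sieved}
g|\Pi=a\,g_{G,1}(4N\tau)|\Pi+\sum_{\Sh(\pi)\neq G}g_\pi|\Pi .
\end{equation}

We expand the last sum by Lemma \ref{span}, and apply Lemma \ref{block} to every term. This gives a datum with
\[
A=J_0(N)\times\prod_iA_i,\qquad\omega_\ell=\kappa\,\omega_G+\sum_i\kappa_i\,\omega_{G_i},\qquad\kappa\neq0.
\]
Here $G_i$ is a newform of level $N_i$, the variety $A_i$ is the twist of $J_0(N_i)$ by a character $\chi_{c_i}$, and the newform belonging to $G_i\otimes\chi_{c_i}$ is different from $G$.

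It also gives a logarithmic series $\sum m^{-1/2}\ell(u_m)q^m$. By Proposition \ref{basic} this series is congruent to $M|(-\Pi)$ modulo $\cF$, so it has finite rank. Put $P_m=[u_m]$. For $m\equiv-1\bmod R$, the component of $P_m$ in the first factor of $A$ is the class of $y(-m,1)$.

\smallskip\noindent{\it Step $2$: an abelian subvariety.}
The elements $\lambda(1\otimes P_m)$ span a space $\cC$ of finite dimension. Take $p_0$ from Corollary \ref{sep}, and then $m$ from Lemma \ref{nontorsion}. The corollary, applied to $x=1\otimes P_m$, gives $1\otimes P_m\in\cR$. By (3) of Proposition \ref{rel}, $\omega_\ell$ vanishes on $B:=B_{P_m}$. Every conjugate of $P_m$ is $\pm P_m$, so $B$ is defined over $\Q$.

\smallskip\noindent{\it Step $3$: the component of $G$.}
For a large prime $t$, let $T(t)$ be the endomorphism of $A$ that is $T_t$ on $J_0(N)$ and $\chi_{c_i}(t)T_t$ on $A_i$. By the Eichler--Shimura relation, it acts on the 2-adic Tate module of $A$ as $\operatorname{Frob}_t+t\operatorname{Frob}_t^{-1}$. So it preserves the Tate module of $B$, and hence $B$ itself.

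The differentials $\omega_G$ and $\omega_{G_i}$ are eigenvectors of $T(t)$, with eigenvalues $a_G(t)$ and $\chi_{c_i}(t)a_{G_i}(t)$. By strong multiplicity one, for each $i$ these two eigenvalues differ for some large $t$. So a polynomial in the operators $T(t)^*$, with complex coefficients, takes $\omega_\ell$ to $\omega_G$. Hence $\omega_G$ vanishes on the image of $B$ in $J_0(N)$.

This image is defined over $\Q$, so all Galois conjugates of $\omega_G$ vanish on it too. It therefore maps to zero in $A_G$. Thus $y(-m,1)$ is zero in $A_G(\Qb)\otimes\Q$, which contradicts the choice of $m$. \qed

\section{Mixed forms}

\proof[ of Theorem \ref{B}]
We first reduce to the case that the $f_j$ have algebraic coefficients. Since they have finite rank, we can write $f_j=\sum_ia_{ij}h_i$, where $a_{ij}\in\C$ and the $h_i$ are linearly independent series with algebraic coefficients. The matrix $(a_{ij})$ has rank $n$, and
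\[
\sum_jf_jM_j=\sum_ih_i\Bigl(\sum_ja_{ij}M_j\Bigr).
\]
If all the shadows $\sum_ja_{ij}g_j$ lie in $\Theta$, then so do the $g_j$. So we may replace the $f_j$ by the $h_i$.

By Proposition \ref{log} there is a single datum $(E,\ell)$ such that
\[
M_j\equiv\sum_{m>0}m^{-1/2}\ell(u_{j,m})\,q^m\pmod{\cF}
\]
for all $j$, with $[u_{j,m}]\in\cM_m$. Consider the formal series
\[
Y_j:=\sum_{m>0}\bigl(m^{-1/2}\otimes[u_{j,m}]\bigr)q^m,
\]
with coefficients in $\Qb\otimes\cM$. For a prime $p$, let $Y_j^{(p)}$ be the part of $Y_j$ in which $\operatorname{ord}_p(m)$ is odd.

Since $\cF$ is a ring and $\sum f_jM_j\in\cF$, the map $\lambda$ sends all coefficients of $\sum f_jY_j$ into one space $\cC$ of finite dimension. Apply Corollary \ref{sep} to each coefficient. As $\cR\subset\ker\lambda$, we find for every prime $p>p_0$
\begin{equation}\label{key}
\sum_jf_j\cdot\lambda\bigl(Y_j^{(p)}\bigr)=0 .
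\end{equation}
This is an identity of $q$-series with coefficients in $\C/\cP$.

Choose $N$ such that all exponents in the $f_j$ and the $Y_j$ lie in $\frac1N\Z$. Choose $X\geq1$ such that the exponents in the $f_j$ are at least $-X$, and such that the parts of the $f_j$ with exponents at most $X$ are already linearly independent.

Let $p>p_1:=\max(p_0,2NX)$. The exponents in $Y_j^{(p)}$ lie in $\frac pN\Z$, so any two of them are more than $2X$ apart. Suppose that the series $\lambda(Y_j^{(p)})$ are not all zero. Let $m_0$ be the least exponent that occurs in one of them, and let $e_j\in\C/\cP$ be the coefficient of $q^{m_0}$ in $\lambda(Y_j^{(p)})$. All later terms contribute to \eqref{key} only at exponents greater than $m_0+X$. So $\sum_je_jf_j$ has no terms with exponent at most $X$. By the choice of $X$, all $e_j$ are zero, which is a contradiction.

We have shown that $\ell(u_{j,m})\in\cP$ whenever $\operatorname{ord}_p(m)$ is odd for some $p>p_1$. The other $m$ lie in finitely many square classes, and each $\cM_m$ has finite dimension. Hence every $M_j$ has finite rank. Proposition \ref{pure} now gives $g_j\in\Theta$. \qed

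\proof[ of Theorem \ref{A}]
Choose mock modular forms $M_j$ with shadows $g_j$. Then
\[
h_0:=F-\sum_jf_jM_j=\Bigl(F+\sum_jf_jg_j^*\Bigr)-\sum_jf_j\,(M_j+g_j^*)
\]
is a weakly holomorphic modular form of weight $k$.

$(1)\Rightarrow(2)$. The series $F-h_0$ has finite rank, so Theorem \ref{B} applies.

$(2)\Rightarrow(3)$. By Proposition \ref{lerch} we can take the $M_j$ to be linear combinations of functions $\mu_\alpha(c\tau)$.

$(3)\Rightarrow(4)$. The $\mu_\alpha$ have integer coefficients, and each $h_i$ is a linear combination of weakly holomorphic forms with integer coefficients.

$(4)\Rightarrow(1)$. This is clear.

Finally, let $F$ have algebraic coefficients. By (4) we have $F=\sum a_iF_i$, where the $F_i$ are linearly independent mixed mock modular forms with integer coefficients. The $a_i$ form the unique solution of a linear system over $\Qb$, so they are algebraic. The last assertions of the theorem follow. \qed

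\begin{remark}
An Eulerian series with algebraic parameters, in any number of summation variables, has algebraic coefficients. So if it is a mixed mock modular form in our sense, it satisfies an identity of the shape (3). Ramanujan's mock theta conjectures, proved by Hickerson \cite{Hi}, are identities of this general kind. Theorem \ref{A} shows that such an identity always exists, although it does not tell us how to find it.
\end{remark}

\section{Other shadows}

The theorems are proved for cusp forms of weight $3/2$ on congruence subgroups, the class that contains the shadows of Ramanujan's functions and of Zwegers's indefinite $\theta$-series. I have not treated Eisenstein series of weight $3/2$, shadows on noncongruence subgroups, or general forms of higher depth.

For shadows of integral weight the analogous statement is false. Bruinier, Ono and Rhoades \cite{BOR} showed that newforms of weight at least 2 with complex multiplication are, up to a constant, shadows of mock modular forms with algebraic coefficients.

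For shadows of half-integral weight at least $5/2$, the coefficients are related to Heegner cycles of higher codimension. No algebraic group is known that could replace the generalized Jacobian there, and the method of Chapter 2 does not apply.

\begin{thebibliography}{99}
\bibitem{AGOR} C. Alfes, M. Griffin, K. Ono and L. Rolen, \emph{Weierstrass mock modular forms and elliptic curves}, Res. Number Theory \textbf{1} (2015).
\bibitem{AS} C. Alfes-Neumann and M. Schwagenscheidt, \emph{On a theta lift related to the Shintani lift}, Adv. Math. \textbf{328} (2018), 858--889.
\bibitem{BM} E.M. Baruch and Z. Mao, \emph{Central value of automorphic $L$-functions}, Geom. Funct. Anal. \textbf{17} (2007), 333--384.
\bibitem{Br} J.H. Bruinier, \emph{Harmonic Maass forms and periods}, Math. Ann. \textbf{357} (2013), 1363--1387.
\bibitem{BF} J.H. Bruinier and J. Funke, \emph{On two geometric theta lifts}, Duke Math. J. \textbf{125} (2004), 45--90.
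\bibitem{BO} J.H. Bruinier and K. Ono, \emph{Heegner divisors, $L$-functions and harmonic weak Maass forms}, Ann. of Math. (2) \textbf{172} (2010), 2135--2181.
\bibitem{BOR} J.H. Bruinier, K. Ono and R.C. Rhoades, \emph{Differential operators for harmonic weak Maass forms and the vanishing of Hecke eigenvalues}, Math. Ann. \textbf{342} (2008), 673--693.
\bibitem{BS} J.H. Bruinier and M. Schwagenscheidt, \emph{Algebraic formulas for the coefficients of mock theta functions and Weyl vectors of Borcherds products}, J. Algebra \textbf{478} (2017), 38--57.
\bibitem{BFH} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990), 543--618.
\bibitem{CD} M.C.N. Cheng and J.F.R. Duncan, \emph{Optimal mock Jacobi theta functions}, Adv. Math. \textbf{372} (2020); arXiv:1605.04480.
\bibitem{DMZ} A. Dabholkar, S. Murthy and D. Zagier, \emph{Quantum black holes, wall crossing, and mock modular forms}, arXiv:1208.4074.
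\bibitem{GKZ} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series. II}, Math. Ann. \textbf{278} (1987), 497--562.
\bibitem{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.
\bibitem{Hi} D. Hickerson, \emph{A proof of the mock theta conjectures}, Invent. Math. \textbf{94} (1988), 639--660.
\bibitem{LS} Y. Li and M. Schwagenscheidt, \emph{Mock modular forms with integral Fourier coefficients}, Adv. Math. \textbf{399} (2022); arXiv:2101.05583.
\bibitem{LO} J. Lovejoy and R. Osburn, \emph{Mixed mock modular $q$-series}, arXiv:1304.1905.
\bibitem{Roy} D. Roy, \emph{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory \textbf{41} (1992), 22--47.
\bibitem{RW} D. Roy and M. Waldschmidt, \emph{Autour du th\'eor\`eme du sous-groupe alg\'ebrique}, Canad. Math. Bull. \textbf{36} (1993), 358--367.
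\bibitem{Se} J.-P. Serre, \emph{Algebraic Groups and Class Fields}, Graduate Texts in Mathematics 117, Springer, 1988.
\bibitem{Sh} G. Shimura, \emph{Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton University Press, 1971.
\bibitem{Wdt} M. Waldschmidt, \emph{On the transcendence method of Gel'fond and Schneider in several variables}, New Advances in Transcendence Theory (A. Baker, ed.), Cambridge University Press, 1988, pp.~375--398.
\bibitem{W1} J.-L. Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. \textbf{59} (1980), 1--132.
\bibitem{W2} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. \textbf{3} (1991), 219--307.
\bibitem{Za} D. Zagier, \emph{Ramanujan's mock theta functions and their applications}, S\'eminaire Bourbaki, Exp.~986, Ast\'erisque \textbf{326} (2009), 143--164.
\bibitem{Zw} S.P. Zwegers, \emph{Mock Theta Functions}, Ph.D. thesis, Universiteit Utrecht, 2002; arXiv:0807.4834.
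\end{thebibliography}
\end{document}
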